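\documentclass[a4paper,10pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}
\newtheorem{theor}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sz}{\mathbf{S}_0}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathsf{A}}
\newcommand{\Rot}{\mathsf{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\mres}{\,\llcorner\,}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title{\textbf{Curved line defects in equilibria\\ of a three-dimensional Landau-de Gennes model}}
\author{Claude}
\date{Autonomous unpublished manuscript}
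\maketitle

\begin{abstract}
We study equilibria, minimizing or not, of the Landau-de Gennes energy in three dimensions, when the elastic constant $\eps^2$ tends to zero and the energy is of order $|\log\eps|$. In this regime the line defects of minimizers become straight, and so do the vortex lines of \emph{all} solutions of the complex Ginzburg-Landau equation. We prove that this fails for nematic equilibria. For all material constants, every circle and every circular helix is a limit of half-integer disclination lines of exact solutions. The line is held in place by a sheet of harmonic spheres. For arbitrary equilibria, we show that the limit lines are rectifiable and that their curvature is bounded by the energy around them, with a constant that our examples attain. The circles come from new entire solutions: point defects of large degree $k$ whose core is a thin ring of radius comparable to $ke^{8k/\pi}$.
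\end{abstract}

\section{Introduction}

\subsection{Line defects in nematic liquid crystals}

The characteristic defects of a nematic liquid crystal are lines, called disclinations, around which the molecular axis makes half a turn. In the Landau-de Gennes theory a disclination has a thin core, and its energy per unit length diverges logarithmically as the core shrinks. One expects a line under such a large tension to be straight at equilibrium.

For energy minimizers this is a theorem. Canevari~\cite{Can} proved that the energy concentrates on a set which, inside the domain, is a locally finite union of segments. Canevari and Orlandi~\cite{CO} showed by $\Gamma$-convergence that this set minimizes length in a homology class. Fu, Wang and Wang~\cite{FWW} obtained uniform estimates, and Canevari, Fu and Wang~\cite{CFW1,CFW2} extended the theory to all vacuum manifolds with finite fundamental group. In each of these works, straightness comes from minimality.

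For the complex Ginzburg-Landau equation minimality is not needed. By the work of Lin and Rivi\`ere~\cite{LR} and of Bethuel, Brezis and Orlandi~\cite{BBO}, the vortex lines of arbitrary solutions with logarithmic energy converge to a stationary varifold. The rest of the limit energy is a smooth density $|\nabla h|^2$, with $h$ harmonic, which exerts no force on the lines~\cite{BOS}. Stationary varifolds of dimension one are made of straight segments~\cite{AA}. Helical Ginzburg-Landau vortices do exist~\cite{DPMR}, but they collapse onto a straight line in the limit.

Does the same hold for all Landau-de Gennes equilibria? The Ginzburg-Landau proofs rest on a Hodge decomposition which is not available for general targets, as pointed out in~\cite{CFW1}, and to our knowledge the question has remained open. In this paper we show that the answer is negative, and we give the sharp inequality that replaces straightness.

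\subsection{The Landau-de Gennes functional}

We use the setting of~\cite{Can}. Let $\Sz$ be the space of symmetric traceless $3\times3$ matrices. For $\Omega\subseteq\R^3$ and $Q\colon\Omega\to\Sz$, set
\[
 E_\eps(Q,\Omega):=\int_\Omega e_\eps(Q),\qquad e_\eps(Q):=\frac12|\nabla Q|^2+\frac1{\eps^2}f(Q),
\]
\[
 f(Q):=f_0-\frac a2\tr Q^2-\frac b3\tr Q^3+\frac c4(\tr Q^2)^2 .
\]
Here $a,b,c>0$ are arbitrary, and $f_0$ is such that $\min f=0$. The zero set of $f$ is the projective plane
\[
 \NN=\psi(\mathbb S^2),\qquad \psi(\n):=s_*\Big(\n^{\otimes2}-\frac13\Id\Big),\qquad s_*:=\frac{b+\sqrt{b^2+24ac}}{4c}.
\]
We write $d(Q):=\dist(Q,\NN)$. We fix a small $\delta>0$ and denote by $\Pi$ the nearest-point projection from $\{d\le2\delta\}$ onto $\NN$. A loop in $\{d\le 2\delta\}$ is \emph{non-trivial} if its projection is not contractible in $\NN$. The tension of a disclination is $\kappa_*|\log\eps|$ to leading order, where $\kappa_*:=\pi s_*^2/2$.

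An \emph{equilibrium} is a smooth solution of the Euler-Lagrange system
\begin{equation}\label{EL}\tag{EL$_\eps$}
 \eps^2\Delta Q=-aQ-b\Big(Q^2-\frac13|Q|^2\Id\Big)+c|Q|^2Q .
\end{equation}
We consider equilibria $Q_\eps$ that satisfy, for some constant $M$,
\begin{equation}\label{H}\tag{H}
 E_\eps(Q_\eps,\Omega)\le M(|\log\eps|+1),\qquad \|Q_\eps\|_{L^\infty(\Omega)}\le M,
\end{equation}
and we set $\mu_\eps:=|\log\eps|^{-1}e_\eps(Q_\eps)\dd x$. Cylindrical coordinates are denoted by $(\rho,\varphi,z)$.

\subsection{Main results}

Given $R>0$ and $p\in\R$, let $w(\rho):=(\rho^2+p^2)^{1/2}$ and
\[
 \Gamma:=\{(R\cos t,R\sin t,pt)\colon t\in\R\},\qquad
 \mathscr W:=\{(\rho\cos t,\rho\sin t,pt)\colon \rho>R,\ t\in\R\}.
\]
The curve $\Gamma$ is a circle if $p=0$ and a helix otherwise. The surface $\mathscr W$ is ruled by the half-lines that leave $\Gamma$ in the direction opposite to its curvature vector.

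\begin{theor}\label{th:curved}
Let $R>0$, $p\in\R$, and let $\Omega\subseteq\R^3$ be a bounded domain. There exist $\eps_n\searrow0$ and equilibria $Q_{\eps_n}$ on $\Omega$ that satisfy~\eqref{H} and have the following properties.
\begin{enumerate}
\item $d(Q_{\eps_n})\to0$ locally uniformly in $\Omega\setminus\Gamma$.
\item If $D\subseteq\Omega$ is a closed disk that meets $\Gamma$ transversely at a single, interior point, then $Q_{\eps_n}$ is non-trivial on $\partial D$ for large $n$.
\item As measures in $\Omega$,
\[
 \mu_{\eps_n}\rightharpoonup^*\kappa_*\,\HH^1\mres\Gamma+\frac{\kappa_*R}{w(R)\,w(\rho)}\,\HH^2\mres\mathscr W .
\]
\end{enumerate}
\end{theor}

Thus every curve with constant positive curvature and constant torsion is the limit of the disclination lines of equilibria, and it carries the usual tension $\kappa_*$. In particular, a contractible loop of fixed size can stay in equilibrium as $\eps\to0$, which is impossible for minimizers~\cite[Proposition~2]{Can}. Along $\Gamma$, the density of the sheet $\mathscr W$ equals $\kappa_*R/w(R)^2$, that is, tension times curvature.

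The circles are obtained by rescaling entire solutions. Let $\n_k\colon\mathbb S^2\to\mathbb S^2$ be the harmonic map of degree $k$ given by $\zeta\mapsto\zeta^k$ in stereographic coordinates.

\begin{theor}\label{th:ring}
There exist $k_0$ and $C$, depending only on $a,b,c$, with the following property. For every integer $k\ge k_0$ there are a solution $Q_k\colon\R^3\to\Sz$ of~\eqref{EL} with $\eps=1$, $|Q_k|\le C$, and a circle $\mathscr C_k=\{\rho=R_k,\ z=0\}$ such that:
\begin{enumerate}
\item $C^{-1}ke^{8k/\pi}\le R_k\le Cke^{8k/\pi}$.
\item For every $r\ge2R_k$,
\[
 0\le 8\pi s_*^2k\,r-E_1(Q_k,B_r)\le CR_k,\qquad
 \|Q_k(r\,\cdot)-\psi(\n_k)\|_{L^2(\mathbb S^2)}^2\le CR_k/r .
\]
\item $d(Q_k)<\delta$ on the set $\{\dist(\cdot,\mathscr C_k)\ge C\}$, and $Q_k$ is non-trivial on every loop in this set that links $\mathscr C_k$ once.
\end{enumerate}
\end{theor}

Seen from far away, $Q_k$ is a point defect of degree $k$. Its core is a ring of bounded thickness and exponentially large radius, and the exponent $8/\pi$ does not depend on the material. Lemma~\ref{lemma:long} shows that, for any bounded entire solution, the diameter of a connected core is at most exponential in the energy density at infinity. That a hedgehog may open into a ring was predicted by Mori and Nakanishi~\cite{MN}. Ring-shaped cores of degree-one defects were constructed, in the low-temperature limit, by Yu~\cite{Yu} and by Dipasquale, Millot and Pisante~\cite{DMP}.

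Our last result applies to all equilibria, with no assumption of symmetry or stability. Given a sequence $Q_{\eps_n}$ and $\eta>0$, let $\mathscr S_\eta$ be the set of points $x\in\Omega$ such that, along a subsequence, $x=\lim x_n$ and $x_n$ lies in a connected subset of $\{d(Q_{\eps_n})\ge\eta\}$ of diameter at least $\eps_n^{1/2}$. The set $\mathscr S_{\mathrm{line}}:=\mathscr S_\delta$ collects the limits of the defect lines.

\begin{theor}\label{th:general}
Let $Q_{\eps_n}$ be equilibria on $\Omega$ that satisfy~\eqref{H}, with $\eps_n\to0$ and $\mu_{\eps_n}\rightharpoonup^*\mu_0$. Then $\Theta(x):=\lim_{r\to0}\mu_0(B_r(x))/2r$ exists at every point of $\Omega$, and the following holds.
\begin{enumerate}
\item The set $\Sigma:=\{\Theta>0\}$ is countably $\HH^1$-rectifiable, with unit tangent $\tau$, and $\mu_0=\Theta\,\HH^1\mres\Sigma+\mu_{\mathrm d}$, where $\mu_{\mathrm d}$ vanishes on sets of finite length. There is a field $\mathsf B$ of symmetric matrices, with eigenvalues in $[-1,1]$, such that
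\[
 \operatorname{div}\big(\Theta\,\tau\otimes\tau\,\HH^1\mres\Sigma+\mathsf B\,\mu_{\mathrm d}\big)=0\qquad\text{in }\Omega .
\]
\item For each $\eta>0$, the set $\mathscr S_\eta$ is closed in $\Omega$ and $\inf_{\mathscr S_\eta}\Theta>0$. Hence it is rectifiable and has finite length.
\item Let $\gamma\subseteq\Omega$ be a smooth, compact, embedded curve with curvature vector $\mathbf H$, and let $N_\sigma$ be the union of its normal disks of radius $\sigma$. Then
\begin{equation}\label{curvature}
 \int_\gamma\Theta\,|\mathbf H|\dd\HH^1\le\liminf_{\sigma\to0}\frac{\mu_0(N_\sigma\setminus\gamma)}{\sigma}.
\end{equation}
\end{enumerate}
\end{theor}

By~\eqref{curvature}, a smooth limit line can bend only if the energy within distance $\sigma$ from it is at least of order $\sigma$, as it is for a sheet. In Theorem~\ref{th:curved} we have $\mathscr S_{\mathrm{line}}=\Gamma\cap\Omega$, and \emph{equality holds in~\eqref{curvature} for every arc of~$\Gamma$}. The proof of Theorem~\ref{th:general} is a short adaptation of standard arguments~\cite{AS,Can}. The substance of the paper is in Theorems~\ref{th:curved} and~\ref{th:ring}.

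\medskip
Let us describe the mechanism. We minimize the energy among maps for which a motion along $\Gamma$ acts as a rotation of the director about the vertical axis, with a large speed $k\sim|\log\eps|$. This symmetry acts like a strong external field, and makes the director vertical almost everywhere. The half-turn around the disclination is squeezed into a wall of thickness $1/k$ along $\mathscr W$. In three dimensions, the wall is a row of about $k$ straight tubes that end on the line. The cross-section of each tube covers $\mathbb S^2$ once, so its tension is $8\pi s_*^2$. Together, the tubes pull on the line with a force of order $|\log\eps|$. Nothing similar is possible when the vacuum manifold is a circle.

For a ring of radius $R$ and $\eps=1$, the energy of the line minus that of the tubes it replaces is
\[
 2\pi\kappa_*R\log(R/k)-8\pi s_*^2kR+O(R).
\]
The two main terms cancel to leading order, and the minimum is at $R\approx ke^{8k/\pi}$. To locate the ring we therefore need a lower bound with an error $O(R)$, uniformly in $k$ and in the size of the domain. We obtain it from one-dimensional estimates on two disjoint families of curves. On spheres we use a version of the Belavin-Polyakov inequality~\cite{BP}. Near the ring we use a version of the ball construction of Jerrard and Sandier~\cite{Jer,San}.

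Walls that end on defect lines are familiar in the presence of an external field~\cite{MV}. Limit energies that couple defects and walls were derived by Alouges, Chambolle and Stantejsky~\cite{ACS} for nematics in a magnetic field, and in~\cite{BCDP,GMM} for planar models. Here there is no field: the equation~\eqref{EL} produces the wall by itself. Symmetry was used to find non-minimizing planar equilibria in~\cite{INSZ}.

\subsection{Concluding remarks and open questions}

Equilibria are stationary solutions of the gradient flow. Hence Theorem~\ref{th:curved} also shows that, under~\eqref{H} alone, disclinations need not move by curvature. This is in contrast with the theorem of Bethuel, Orlandi and Smets for Ginzburg-Landau vortices~\cite{BOS}.

We leave three questions open. First, our solutions are obtained by minimizing under a symmetry constraint, and we do not know whether they are stable under all perturbations. Second, their boundary values depend on $\eps$, and we do not know whether curved lines occur for a fixed boundary datum. Third, the balance of forces can be met formally by any smooth curve with positive curvature, if the tubes are placed along its principal normals. Are all such curves limits of disclinations, at least locally? Minimization does not answer this, because without symmetry a tube can be cut by a pair of point defects.

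\medskip
Section~\ref{sect:prelim} contains the one-dimensional estimates and the model for the end of a wall. Theorem~\ref{th:general} is proved in Section~\ref{sect:general}. In Section~\ref{sect:ring} we prove Theorem~\ref{th:ring} and deduce Theorem~\ref{th:curved} for circles. Section~\ref{sect:helix} deals with helices.

\section{Preliminary results}\label{sect:prelim}

Unless stated otherwise, $C$ denotes positive constants that depend only on $a,b,c$. We write $E:=E_1$, and $|J|$ for the Lebesgue measure of a set $J\subseteq\R$. The rotation of angle $t$ about $\e_3$ is $\Rot_t=\exp(t\A)$, and $[\A,Q]:=\A Q-Q\A$.

\subsection{Properties of $f$ and of equilibria}

The minimum of $f$ is non-degenerate in the directions normal to $\NN$ (see~\cite[Section~2.1]{Can}), so
\begin{equation}\label{fd}
 f(Q)\ge C^{-1}d(Q)^2\qquad\text{for all }Q\in\Sz .
\end{equation}
We take $\delta$ so small that, on $\{d\le2\delta\}$, the map $\Pi$ is smooth and
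\[
 |X|^2\ge\theta\,|\mathrm D\Pi(Q)X|^2\quad\text{for all }X\in\Sz,\qquad\text{where }\theta:=1-C_0d(Q)\ge\tfrac12 .
\]
The projection commutes with conjugation by orthogonal matrices. A unit vector $\n$ with $\Pi(Q)=\psi(\n)$ is called a \emph{director} of $Q$. Along a path $P$ in $\{d\le2\delta\}$ with continuous director $\n$, we have
\begin{equation}\label{director}
 \frac12|P'|^2\ge\theta s_*^2|\n'|^2,\qquad \frac12|[\A,P]|^2\ge\theta s_*^2(1-n_3^2).
\end{equation}

If $Q$ is an equilibrium with $\eps=1$, the Pohozaev identity (see~\cite[Section~2.3]{Can}) gives, for concentric balls,
\begin{equation}\label{mono}
 \frac{\mathrm d}{\mathrm dr}\frac{E(Q,B_r)}r=\frac1r\int_{\partial B_r}|\partial_rQ|^2\dd\HH^2+\frac2{r^2}\int_{B_r}f(Q).
\end{equation}

\begin{lemma}\label{lemma:long}
Let $r\ge2$, and let $Q$ be an equilibrium on $B_{r+1}(x_0)$ with $\eps=1$ and $|Q|\le M$. If $\{d(Q)\ge\eta\}$ contains $x_0$ and meets $\partial B_t(x_0)$ for every $0<t\le r$, then
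\[
 r^{-1}E(Q,B_r(x_0))\ge C(M,\eta)^{-1}\log r .
\]
\end{lemma}

\begin{proof}
By elliptic estimates, $|\nabla Q|\le C(M)$ on $B_r(x_0)$. Pick a point of $\{d(Q)\ge\eta\}$ at each integer distance $j\le r-1$ from $x_0$. By~\eqref{fd}, $f(Q)$ is bounded below on disjoint balls of a fixed radius around these points. Hence $\int_{B_t(x_0)}f(Q)\ge t/C(M,\eta)$ for $1\le t\le r$. Now integrate~\eqref{mono} over $(1,r)$.
\end{proof}

\subsection{Tensors that are fixed by a reflection}

Let $\mathsf K$ be one of the matrices
\[
 \mathsf S:=\operatorname{diag}(1,1,-1),\qquad \mathsf J:=\operatorname{diag}(1,-1,-1),
\]
and let $Q\in\Sz$ commute with $\mathsf K$. We say that $Q$ is \emph{bad} if $d(Q)\ge\delta$. Otherwise its director satisfies $\mathsf K\n=\pm\n$, and we say that $Q$ has \emph{type} $\pm$. The type is locally constant. Directors of opposite types are orthogonal. For both choices of $\mathsf K$, a director of type $+$ satisfies $n_3=0$.

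\begin{lemma}\label{lemma:parity}
Let $P\colon\R/2\pi\mathbb Z\to\{d<\delta\}$ be continuous, with $P(-t)=\mathsf KP(t)\mathsf K$. If $P(0)$ and $P(\pi)$ have opposite types, then $P$ is non-trivial.
\end{lemma}

\begin{proof}
We may assume that $P(0)$ has type $+$. Choose a continuous director $\n$ on $[0,\pi]$. Then $\n(-t):=\mathsf K\n(t)$ extends it continuously to $[-\pi,\pi]$, and $\n(-\pi)=-\n(\pi)$.
\end{proof}

\subsection{Energy estimates on curves}

The first estimate is the cost of one half of a wall. No condition is imposed at the right endpoint.

\begin{lemma}\label{lemma:wall}
There exists $C_1$ with the following property. Let $k\ge1$, $Y\geq0$ and $\omega\ge C_1k$. Let $P\in H^1([0,Y],\Sz)$ be such that $d(P(0))<\delta$ and the director of $P(0)$ is orthogonal to $\e_3$. Then
\[
 I:=\int_0^Y\Big(\frac12|P'|^2+\frac{k^2}2|[\A,P]|^2+\frac{\omega^2}2f(P)\Big)\dd y\ \ge\ 2s_*^2k\Big(1-e^{-kY/4}-\frac{Ck^2}{\omega^2}\Big).
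\]
\end{lemma}

\begin{proof}
We may assume that $I\le2s_*^2k$. Write $d:=d(P)$. By~\eqref{fd}, the integrand is at least $C^{-1}\omega|(d^2)'|$. So $d\le2\delta$ on $[0,Y]$ if $C_1$ is large. Let $\n$ be a continuous director, and set
\[
 g:=|\n'|,\qquad h:=k(1-n_3^2)^{1/2},\qquad\text{so that}\quad gh\ge k|n_3'| .
\]
By~\eqref{fd} and~\eqref{director}, the integrand is at least $F:=\theta s_*^2(g^2+h^2)+C^{-1}\omega^2d^2$. On the one hand $F\ge s_*^2h^2/2$, so $\int h^2\le4k$ and $\int h^4\le4k^3$. On the other hand $\theta g^2\ge2gh-h^2/\theta$, so
\[
 F\ge2s_*^2gh-Cd\,h^2+C^{-1}\omega^2d^2\ge2s_*^2k|n_3'|-Ch^4/\omega^2 .
\]
Set $u:=1-|n_3|$, and note that $u(0)=1$ and $h^2\ge k^2u$. We use the second bound for $F$ on $[0,y]$ and the first on $[y,Y]$. This gives
\[
 I+\frac{Ck^3}{\omega^2}\ge2s_*^2k\,(1-u(y))+\frac{s_*^2k^2}2\int_y^Yu\qquad\text{for all }y\in[0,Y].
\]
Write the left-hand side as $2s_*^2k(1-m)$, and let $v(y):=m+\frac k4\int_y^Yu$. The inequality says that $v\le u$. Hence $v'\le-kv/4$ and $m=v(Y)\le e^{-kY/4}u(0)$.
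\end{proof}

\begin{lemma}\label{lemma:quarter}
Let $\ell\ge1$ and $P\in H^1([0,\pi\ell],\Sz)$. Suppose that $d(P)<\delta$ at both endpoints, and that the directors there are orthogonal. Then
\[
 \int_0^{\pi\ell}\Big(\frac12|P'|^2+\frac12f(P)\Big)\ge\frac{\kappa_*}{2\ell}-\frac C{\ell^3}.
\]
\end{lemma}

\begin{proof}
We may assume that $\ell$ is large and that the left-hand side is at most $\kappa_*/2\ell$. As before, $d\le2\delta$ on the whole interval. With $g:=|\n'|$ and the constant $h:=1/2\ell$, the integrand is at least
\[
 \theta s_*^2g^2+C^{-1}d^2\ge s_*^2(2gh-h^2)-Ch^4 .
\]
Since $\int g\ge\pi/2$, integration gives the result.
\end{proof}

\subsection{Growing intervals}

\begin{lemma}\label{lemma:grow}
Let $Z\subseteq\R$ be a compact set, covered by $N$ open intervals of radius $1$ with centres in $Z$. Let $\R\setminus Z$ carry a locally constant sign, equal to $-$ near $-\infty$ and to $+$ near $+\infty$. Let $\ell>N$. Then there are a time $t_*\in[\log(\ell/N),\log\ell]$ and increasing closed intervals $(I_t)_{0\le t\le t_*}$, of radius $\ell_t$, with the following properties.
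\begin{enumerate}
\item The endpoints of $I_t$ lie outside $Z$ and have opposite signs. Those of $I_{t_*}$ have signs $-$ and $+$, from left to right.
\item Except for finitely many jumps, the centre of $I_t$ is constant and $\ell_t'=\ell_t$.
\item $e^t\le\ell_t\le\min\{Ne^t,\ell\}$, and $I_t\supseteq[x_0-e^t,x_0+e^t]$, where $x_0$ is the centre of $I_0$.
\item The points to the right of $I_{t_*}$ that do not have sign $+$ form a set of measure at most $2\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start from the connected components of the union of the $N$ closed intervals. Dilate each component about its centre at the rate $e^t$, and replace intervals by their union whenever they touch. The sum of the radii is $\sigma_0e^t$, with $1\le\sigma_0\le N$. We stop at the time $t_*$ when it equals $\ell$.

The set $Z$ stays in the interior of the intervals, so endpoints do not change sign while they move. Call an interval odd if its endpoints have opposite signs. At time $t_*$ there is an odd interval. We take $I_{t_*}$ to be the rightmost one. All the gaps to its right have sign $+$, which gives~(iv). An odd interval that is formed by merging has an odd constituent. So we can choose $I_t$ backwards in time with~(i) and~(ii). Finally, all radii are at least $e^t$, so the endpoints of $I_t$ move outwards with speed at least $e^t$. This gives~(iii).
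\end{proof}

We will apply this lemma on a line along which a map $Q$ commutes with $\mathsf K$, with $Z$ the bad set and the sign given by the type. Fix a plane through the line, and let $D_t$ be the disk in this plane with diameter $I_t$. Away from the jump times, the circles $\partial D_t$ are disjoint and sweep out annuli with area element $\ell_t\dd t\dd\HH^1$. By Lemma~\ref{lemma:quarter}, applied to both halves of $\partial D_t$,
\begin{equation}\label{circle}
 \ell_t\int_{\partial D_t}\Big(\frac12|\nabla Q|^2+\frac12f(Q)\Big)\dd\HH^1\ge\kappa_*-Ce^{-2t}.
\end{equation}

\subsection{The end of a wall}\label{subsect:model}

Fix a locally Lipschitz function $\alpha$ on $\{(\xi,\eta)\in\R^2\setminus\{0\}\colon\eta\ge0\}$ such that:
\begin{itemize}
\item $\alpha=2\arctan e^{-\eta}$ for $\xi\ge1$, and $\alpha=0$ for $\xi\le-1$;
\item $\alpha(\xi,0)=\pi/2$ for $\xi>0$, and $\alpha(\xi,0)=0$ for $\xi<0$;
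\item $\alpha=(\pi-\arg(\xi+i\eta))/2$ for $\xi^2+\eta^2\le1/4$;
\item $|\alpha|+|\nabla\alpha|\le Ce^{-\eta}$ for $\eta\ge1$.
\end{itemize}
For $\eta<0$, set $\alpha(\xi,\eta):=\pi-\alpha(\xi,-\eta)$. For $\ell\ge2$, define
\[
 U_\ell(\xi,\eta):=\min\{1,\ell\,|(\xi,\eta)|\}\ \psi(\sin\alpha,0,\cos\alpha).
\]
This map is Lipschitz on $\R^2$, and $U_\ell(\xi,-\eta)=\mathsf KU_\ell(\xi,\eta)\mathsf K$ for both choices of $\mathsf K$. It equals $\psi(\e_3)$ for $\xi\le-1$, and $\psi(\sech\eta,0,\tanh\eta)$ for $\xi\ge1$. Near the origin $|\nabla\alpha|=1/(2|(\xi,\eta)|)$. Therefore
\begin{gather}
 \int_{\{|\xi|<1\}}\Big(\frac12|\nabla U_\ell|^2+\frac12|[\A,U_\ell]|^2+\ell^2f(U_\ell)\Big)\le\kappa_*\log\ell+C,\label{model1}\\
 \int_\R\Big(\frac12|\partial_\eta U_\ell|^2+\frac12|[\A,U_\ell]|^2\Big)\dd\eta=4s_*^2\qquad\text{for }\xi\ge1.\label{model2}
\end{gather}

\section{Arbitrary equilibria: Proof of Theorem~\ref{th:general}}\label{sect:general}

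\emph{Proof of (i).} By~\eqref{mono} and scaling, $r\mapsto\mu_0(B_r(x))/r$ is non-decreasing. So $\Theta$ exists and is finite. The measure $\mu_{\mathrm d}:=\mu_0\mres\{\Theta=0\}$ vanishes on sets of finite length, by the usual density comparison. The measure $\mu_0\mres\Sigma$ has positive and finite one-dimensional density almost everywhere. By Preiss' theorem~\cite{Pre}, it is rectifiable, and so it equals $\Theta\,\HH^1\mres\Sigma$.

The stress tensor $e_\eps(Q_\eps)\delta_{ij}-\partial_iQ_\eps\cdot\partial_jQ_\eps$ is divergence-free. Its eigenvalues lie in $[-e_\eps,e_\eps]$ and its trace is at least $e_\eps$. After division by $|\log\eps|$, a subsequence converges to a divergence-free measure $\mathsf B\mu_0$, where $\mathsf B$ is symmetric, has eigenvalues in $[-1,1]$, and $\tr\mathsf B\ge1$. We now argue as in~\cite{AS} and~\cite[Section~5.1]{Can}. At $\HH^1$-a.e.\ $x\in\Sigma$, the blow-up of $\mathsf B\mu_0$ is $\Theta(x)\mathsf B(x)\,\HH^1\mres\R\tau(x)$. It is divergence-free, so $\mathsf B(x)$ vanishes on $\tau(x)^\perp$. The bounds on the trace and on the eigenvalues then give $\mathsf B(x)=\tau(x)\otimes\tau(x)$.

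\emph{Proof of (ii).} The set $\mathscr S_\eta$ is closed by a diagonal argument. Let $x_n\to x$ be as in its definition, and set $r_n:=\eps_n^{1/2}/3$. The connected set that contains $x_n$ meets all spheres about $x_n$ of radius at most $r_n$. By~\eqref{mono} and Lemma~\ref{lemma:long}, for each small $r>0$ and large $n$,
\[
 \frac{E_{\eps_n}(Q_{\eps_n},B_r(x_n))}r\ge\frac{E_{\eps_n}(Q_{\eps_n},B_{r_n}(x_n))}{r_n}\ge\frac{\log(r_n/\eps_n)}{C(M,\eta)} .
\]
Letting $n\to+\infty$ and then $r\to0$, we obtain $\Theta(x)\ge1/(4C(M,\eta))$. The remaining claims follow from~(i).

\emph{Proof of (iii).} Let $X_0$ be a smooth normal field on $\gamma$ with $|X_0|\le1$, vanishing near the endpoints. Extend it to be constant on small normal disks. Given $\beta>1$, let $\chi$ be smooth, equal to $1$ near $0$ and to $0$ on $[1,+\infty)$, with $0\le\chi\le1$ and $|\chi'|\le\beta$. We test the equation in~(i) with $\chi(\dist(\cdot,\gamma)/\sigma)X_0$. The contribution of $\gamma$ is
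\[
 \int_\gamma\Theta\,\tau\cdot\partial_\tau X_0\dd\HH^1=-\int_\gamma\Theta\,\mathbf H\cdot X_0\dd\HH^1 .
\]
Since $\mathsf B$ has operator norm at most $1$, the rest is bounded by $(\beta/\sigma+C(X_0))\,\mu_0(N_\sigma\setminus\gamma)$. Let $\sigma\to0$ and $\beta\to1$, and take the supremum over $X_0$. \qed

\section{Disclination rings: Proof of Theorem~\ref{th:ring}}\label{sect:ring}

In this section $\eps=1$ and $k$ is a large integer. We set
\[
 \Lambda:=8\pi s_*^2k,\qquad \bar R:=ke^{8k/\pi},\qquad\text{so that}\quad\Lambda=2\pi\kappa_*\log(\bar R/k).
\]

\subsection{The symmetric problem and the upper bound}

We call a map $Q$ \emph{symmetric} if
\[
 Q(\Rot_tx)=\Rot_{kt}Q(x)\Rot_{kt}^{\mathsf T},\qquad Q(\mathsf Sx)=\mathsf SQ(x)\mathsf S .
\]
We use $r:=|x|$ and the Mercator coordinate $y$, defined by $\rho=r\sech y$ and $z=r\tanh y$. The metric on $\partial B_r$ is $\rho^2(\mathrm dy^2+\mathrm d\varphi^2)$. So, for a symmetric map,
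\begin{equation}\label{sphere}
 \int_{\partial B_r}\frac12|\nabla Q|^2\dd\HH^2=2\pi\int_\R\Big(\frac{\rho^2}2|\partial_rQ|^2+\frac12|\partial_yQ|^2+\frac{k^2}2|[\A,Q]|^2\Big)\dd y .
\end{equation}
The homogeneous map
\[
 Q^\infty:=\psi(\n_k),\qquad \n_k=\Rot_{k\varphi}(\sech ky,\,0,\,\tanh ky)^{\mathsf T},
\]
is symmetric. By~\eqref{model2}, it has energy $\Lambda$ on every sphere $\partial B_r$.

Fix $L\ge2\bar R$. Let $Q$ minimize $E(\cdot,B_L)$ among symmetric $H^1$ maps that equal $Q^\infty$ on $\partial B_L$. It exists by the direct method. Radial truncation preserves the symmetry, so $|Q|\le\sqrt{2/3}\,s_*$ as in~\cite[Section~6.1]{Can}. Averaging test functions over the compact symmetry group shows that $Q$ is an equilibrium. The first and second derivatives of the boundary datum are bounded, because $k\le L$. Hence
\begin{equation}\label{lip}
 |\nabla Q|\le C\qquad\text{on }B_L,
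\end{equation}
uniformly in $k$ and $L$. We extend $Q$ by $Q^\infty$ outside $B_L$, which preserves~\eqref{lip}. The number
\[
 W:=E(Q,B_{L'})-\Lambda L'
\]
does not depend on $L'\ge L$.

\begin{lemma}\label{lemma:upper}
For large $k$, we have $W\le-C^{-1}\bar R$.
\end{lemma}

\begin{proof}
Let $2k\le R\le\bar R$ and $\ell:=R/k$. Consider the symmetric map
\[
 \Rot_{k\varphi}\,U_\ell\big((r-R)/\ell,\,ky\big)\,\Rot_{k\varphi}^{\mathsf T}.
\]
It is constant for $r\le R-\ell$ and equals $Q^\infty$ for $r\ge R+\ell$. In the remaining shell, $\rho\le R(1+1/k)$. By~\eqref{sphere} and~\eqref{model1}, its energy there is at most $2\pi R(1+1/k)^2(\kappa_*\log\ell+C)$. Since $\log\ell\le8k/\pi$, we obtain
\[
 W\le2\pi R(\kappa_*\log\ell+C_2)-\Lambda R=2\pi R\big(\kappa_*\log(R/\bar R)+C_2\big)
\]
for a constant $C_2>0$. Choose $R:=\bar R\exp(-1-C_2/\kappa_*)$.
\end{proof}

\subsection{The lower bound}

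The tensor $Q(r,0,0)$ commutes with $\mathsf S$. We say that the radius $r$ is bad, or has type $\pm$, if this tensor does. All radii $r\ge L$ have type $+$.

\begin{prop}\label{prop:lower}
Let $k$ be large and $L\ge2\bar R$. There is a number $R\in[C^{-1}\bar R,C\bar R]$ such that the following holds, with $\mathscr C:=\{\rho=R,\ z=0\}$.
\begin{enumerate}
\item $E(Q,B_r)\le\Lambda r$ for all $r$, and $E(Q,B_r)\ge\Lambda r-CR$ for $r\ge R+CR/k$.
\item $\int_{\{r>2R\}}|\partial_rQ|^2\le CR$.
\item Let $\sigma\le R/k$ and $\dist(x,\mathscr C)\ge2\sigma$. Then the union of the balls $B_\sigma(\Rot_tx)$, $t\in\R$, has energy at most $CR$.
\item For $0<Y\le1$ and $r_1<r_2$, the set
\[
 \{r_1<r<r_2\}\cap\big(\{r<R\}\cup\{|y|>Y\}\big)\cap\{\dist(\cdot,\mathscr C)>R/k\}
\]
has energy at most $CR+\Lambda e^{-kY/4}(r_2-r_1)$.
\item There are radii $r_-<R<r_+$, of types $-$ and $+$, with $C^{-1}R/k\le|r_\pm-R|\le CR/k$.
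\end{enumerate}
\end{prop}

\begin{proof}
We set aside half of the potential, and write $e^\flat:=\frac12|\nabla Q|^2+\frac12f(Q)$.

\emph{Step 1: spheres.} Let $r\ge k^2$ have type $+$, and let $0\le Y\le\frac14\log r$. Then $\rho\ge r^{3/4}\ge C_1k$ for $|y|\le Y$. We use~\eqref{sphere} and apply Lemma~\ref{lemma:wall}, with $\omega=r^{3/4}$, on both sides of $y=0$. This gives
\begin{equation}\label{band}
 \int_{\partial B_r\cap\{|y|\le Y\}}\Big(e^\flat-\frac12|\partial_rQ|^2\Big)\dd\HH^2\ge\Lambda(1-e^{-kY/4})-Ck^3r^{-3/2}.
\end{equation}
In particular, with $Y=\frac14\log r$ and $k\ge24$,
\begin{equation}\label{whole}
 \int_{\partial B_r}\Big(e^\flat-\frac12|\partial_rQ|^2\Big)\dd\HH^2\ge\Lambda-Ck^3r^{-3/2}.
\end{equation}
If instead $r\ge k^2$ is bad, then~\eqref{fd} and~\eqref{lip} show that $f(Q)\ge C^{-1}$ on a band of width $C^{-1}$ around the equator of $\partial B_r$. Hence
\begin{equation}\label{badsphere}
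 \frac14\int_{\partial B_r}f(Q)\dd\HH^2\ge C^{-1}r\ge\Lambda .
\end{equation}
Let $V$ be the open set of radii of type $-$, and let $v:=|V|$. Integrating~\eqref{whole} and~\eqref{badsphere}, we get
\[
 W\ge-\Lambda v-Ck^3+\frac14\int f(Q).
\]
By Lemma~\ref{lemma:upper}, it follows that
\begin{equation}\label{first}
 v\ge\frac{\bar R}{Ck},\qquad \int f(Q)\le Ckv .
\end{equation}

\emph{Step 2: finding the ring.} Choose $r_0\in V$ with $v/4\le|V\cap(0,r_0)|\le v/2$. Then $r_0\ge v/4$. Let $Z$ be the set of bad radii larger than $r_0$, and let $N$ be the cardinality of a maximal $1$-separated subset of $Z$. By~\eqref{lip}, around each point of this subset there is a solid torus of thickness $C^{-1}$ on which $f(Q)\ge C^{-1}$, and these tori are disjoint. Therefore
\begin{equation}\label{count}
 \frac14\int f(Q)\ge C^{-1}Nv,
\end{equation}
and $N\le Ck$ by~\eqref{first}. Set $\ell:=v/k$, which is much larger than $N$. We give the sign $-$ to $(-\infty,r_0]$, and to any other point outside $Z$ we give its type. Lemma~\ref{lemma:grow} yields intervals $I_t$. Let $R$ be the centre of $I_0$, and let $r_-<r_+$ be the endpoints of $I_{t_*}$. By Lemma~\ref{lemma:grow}(iii)--(iv),
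\begin{equation}\label{Vleft}
 r_-\ge|V\cap(0,r_-)|\ge v-4\ell>v/2 .
\end{equation}
In particular $r_->r_0$, so the signs on $I_{t_*}$ are the true types.

Let $D_t$ be the disk with diameter $I_t$ in the half-plane $\{\varphi=0\}$, and let $\mathbb T_t$ be the torus obtained by rotating $\partial D_t$. On $\mathbb T_t$ we have $\rho\ge r_-$ and $r\in I_{t_*}$. By~\eqref{circle},
\begin{equation}\label{torus}
 \ell_t\int_{\mathbb T_t}e^\flat\dd\HH^2\ge2\pi r_-(\kappa_*-Ce^{-2t}).
\end{equation}

\emph{Step 3: the balance.} Let $G$ be the set of radii $r\ge k^2$ of type $+$ that are not in $I_{t_*}$. The spheres $\partial B_r$, $r\in G$, do not meet the tori. We add up~\eqref{whole} over $r\in G$, \eqref{torus} over $t\in[0,t_*]$, \eqref{badsphere} over the bad radii $r\ge k^2$, and~\eqref{count}. The last two use the half of the potential that we set aside. We obtain
\begin{equation}\label{balance}
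 W\ge2\pi r_-(\kappa_*t_*-C)-\Lambda(v+2\ell)-Ck^3+C^{-1}Nv .
\end{equation}
Set $\lambda:=\log(v/\bar R)$. Since $t_*\ge\log(\ell/N)$,
\begin{equation}\label{tstar}
 2\pi(\kappa_*t_*-C)\ge\Lambda+2\pi\kappa_*(\lambda-\log N)-C .
\end{equation}
For large $k$ this is at least $\Lambda/2$, because $\lambda\ge-\log(Ck)$ and $N\le Ck$. By~\eqref{Vleft} we can write $r_-=v(1-4/k)+q$ with $q\ge0$. We insert this in~\eqref{balance}, and use $\Lambda\ell\le Cv$ and $k^3\le v$. The term $\log N$ is absorbed by $C^{-1}N$, and we find
\begin{equation}\label{balance2}
 W\ge\frac\Lambda2q+v\Big(2\pi\kappa_*\Big(1-\frac4k\Big)\lambda+C^{-1}N-C\Big).
\end{equation}
Now compare with Lemma~\ref{lemma:upper}, recalling that $v=e^\lambda\bar R$. The bracket must be negative, so $\lambda\le C$. Moreover $e^\lambda(|\lambda|+1)\ge C^{-1}$, so $\lambda\ge-C$. It follows that $N\le C$ and $q\le C\bar R/k$. In summary,
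\[
 C^{-1}\bar R\le R\le C\bar R,\qquad |R-v|\le CR/k,\qquad |t_*-\log(R/k)|\le C .
\]
Lemma~\ref{lemma:grow} now gives~(v), and also
\begin{equation}\label{where}
 \mathbb T_t\subseteq\{e^t\le\dist(\cdot,\mathscr C)\le Ce^t\}.
\end{equation}
By~\eqref{Vleft} and Lemma~\ref{lemma:grow}(iv),
\begin{equation}\label{G}
 |G\cap(0,R)|+|(R,+\infty)\setminus G|\le CR/k .
\end{equation}

\emph{Step 4: the remainders.} The right-hand side of~\eqref{balance} is at least $-CR$, by the computation that led to~\eqref{balance2}, while $W<0$. So everything we discarded in deriving~\eqref{balance} adds up to at most $CR$. In detail, each of the following is at most $CR$:
\begin{itemize}
\item the potential energy $\int f(Q)$;
\item the integral of $e^\flat$ outside the spheres $\partial B_r$, $r\in G$, and the tori $\mathbb T_t$;
\item the integral of $|\partial_rQ|^2$ over $\{r\in G\}$;
\item the difference between the two sides of~\eqref{whole}, integrated over $G$, and that of~\eqref{torus}, integrated over $[0,t_*]$.
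\end{itemize}
This gives~(ii). It also shows that the energy of an open set $X$ is at most
\begin{equation}\label{X}
 CR+\Lambda\,|\{r\in G\colon\partial B_r\cap X\ne\emptyset\}|+CR\,|\{t\colon\mathbb T_t\cap X\ne\emptyset\}| .
\end{equation}
For the sets in~(iii) and~(iv), the last set of times has measure at most $C$, by~\eqref{where}. In~(iii) the set of radii has measure at most $2R/k$, so~(iii) follows. In~(iv), the radii $r<R$ contribute at most $CR$, by~\eqref{G}. For $r>R$ we subtract~\eqref{band}, which replaces $\Lambda$ in~\eqref{X} by $\Lambda e^{-kY/4}+Ck^3r^{-3/2}$. This proves~(iv).

The upper bound in~(i) follows from~\eqref{mono} and $W<0$. For $r\ge r_+$, the lower bound follows by adding up~\eqref{whole} and~\eqref{torus} inside $B_r$, and using~\eqref{tstar} and~\eqref{G}.
\end{proof}

\subsection{The entire solutions}

Fix $k$ and let $L\to+\infty$. By~\eqref{lip} and elliptic estimates, along a subsequence the minimizers converge in $C^2_{\mathrm{loc}}$ to a symmetric entire equilibrium $Q_k$, and the radii $R$ converge to some $R_k$. The estimates (i)--(iv) of Proposition~\ref{prop:lower} pass to the limit. The radii $r_\pm$ converge as well. At the limit radii we have $d(Q_k)\le\delta$, and the director satisfies $\mathsf S\n=\pm\n$.

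Each minimizer equals $Q^\infty$ outside $B_L$. By the Cauchy-Schwarz inequality and Proposition~\ref{prop:lower}(ii), for $r\ge2R$,
\[
 \|Q(r\,\cdot)-Q^\infty\|^2_{L^2(\mathbb S^2)}\le\frac1r\int_{\R^3\setminus B_r}|\partial_rQ|^2\le\frac{CR}r .
\]
This too passes to the limit. We have proved (i) and~(ii) of Theorem~\ref{th:ring}. It remains to exclude defects away from the ring.

\begin{lemma}\label{lemma:clean}
If $k_j\to+\infty$ and $\dist(x_j,\mathscr C_{k_j})\to+\infty$, then $d(Q_{k_j}(x_j))\to0$.
\end{lemma}

\begin{proof}
Write $k=k_j$ and $R=R_{k_j}$. We claim that there are $\sigma_j\to+\infty$ with
\begin{equation}\label{linear}
 E(Q_k,B_{\sigma_j}(x_j))\le C\sigma_j .
\end{equation}
If $\rho(x_j)\ge R/4$, take $\sigma_j:=\min\{\frac12\dist(x_j,\mathscr C_k),R/k\}$. The set in Proposition~\ref{prop:lower}(iii) contains at least $R/(C\sigma_j)$ disjoint rotated copies of $B_{\sigma_j}(x_j)$, which gives~\eqref{linear}. If $\rho(x_j)<R/4$, take $\sigma_j:=R/8$. On the ball we have $\rho<3R/8$, so $|y|>1$ wherever $r\ge R$. Proposition~\ref{prop:lower}(iv), with $Y=1$, gives~\eqref{linear}.

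Suppose that the lemma fails. Then, along a subsequence, $Q_{k_j}(x_j+\cdot)$ converges in $C^2_{\mathrm{loc}}$ to a bounded entire equilibrium $P$ with $d(P(0))>0$. By~\eqref{linear} and~\eqref{mono},
\begin{equation}\label{linear2}
 E(P,B_r)\le Cr\qquad\text{for all }r>0 .
\end{equation}
We may assume that $\rho(x_j)$ either tends to infinity or stays bounded.

In the first case, the circles $\{\Rot_tx_j-x_j\}$ converge to a straight line through the origin, along which $d(P)$ is constant. Lemma~\ref{lemma:long} then contradicts~\eqref{linear2}.

In the second case, $k|[\A,Q_k]|=|\partial_\varphi Q_k|\le C\rho$ implies $[\A,P]=0$. So $P=u\,P_0$, where $P_0:=\psi(\e_3)/|\psi(\e_3)|$ and $u$ is a scalar function. It is a bounded entire solution of $\Delta u=F'(u)$, with $F(u):=f(uP_0)\ge0$. For such solutions, Modica's estimate~\cite{Mod} states that $\frac12|\nabla u|^2\le F(u)$. Hence $2f(P)\ge e_1(P)$, and~\eqref{mono} shows that $r^{-2}E(P,B_r)$ is non-decreasing. By~\eqref{linear2}, the energy of $P$ vanishes. This contradicts $d(P(0))>0$.
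\end{proof}

By Lemma~\ref{lemma:clean}, there are $k_0$ and $C$ such that $d(Q_k)<\delta$ on $\{\dist(\cdot,\mathscr C_k)\ge C\}$ for all $k\ge k_0$. For large $k$ the radii $r_\pm$ lie in this set. So the radii $R_k\pm C$ have type $\pm$. By Lemma~\ref{lemma:parity}, $Q_k$ is non-trivial on the meridian circle of radius $C$ around $\mathscr C_k$. Every loop in the set that links $\mathscr C_k$ once is homotopic to this circle or to its reverse. This completes the proof of Theorem~\ref{th:ring}. \qed

\subsection{Proof of Theorem~\ref{th:curved} for circles}

Let $p=0$. By scaling we may assume that $\Gamma$ has radius $1$. Set
\[
 \eps_k:=1/R_k,\qquad Q_{\eps_k}(x):=Q_k(R_kx).
\]
These are equilibria on $\R^3$. Properties (i) and~(ii) follow from Lemma~\ref{lemma:clean} and Theorem~\ref{th:ring}(iii). We have $|\log\eps_k|=8k/\pi+O(\log k)$, so $\Lambda/|\log\eps_k|\to2\pi\kappa_*$. By Proposition~\ref{prop:lower}(i), condition~\eqref{H} holds on bounded sets, and any limit $\mu_0$ of the measures $\mu_{\eps_k}$ satisfies
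\[
 \mu_0(B_r)=2\pi\kappa_*r\qquad\text{for all }r>1 .
\]
By Proposition~\ref{prop:lower}(iv), with $Y$ fixed and arbitrarily small, $\mu_0$ is supported in $\{z=0,\ \rho\ge1\}$. It is also invariant under rotations about $\e_3$. These three facts give
\[
 \mu_0=\kappa_*\HH^1\mres\Gamma+\kappa_*\rho^{-1}\HH^2\mres\mathscr W ,
\]
which is~(iii). \qed

\section{Helices: Proof of Theorem~\ref{th:curved} for $p\ne0$}\label{sect:helix}

For helices the balance of forces is non-degenerate, and estimates to leading order are enough. Up to a reflection of the domain, $p>0$. Fix $L>R$ such that $\overline\Omega$ is contained in the cylinder $\Omega_L:=\{\rho<L\}$. In this section constants may also depend on $R$, $p$ and $L$, and $o(1)$ refers to $\eps\to0$. We define the real number $k$ by
\[
 4s_*^2k=\kappa_*w'(R)\,|\log\eps| .
\]

\subsection{The symmetric problem and the upper bound}

Let $g_t(x):=\Rot_tx+pt\,\e_3$ be the screw motion, and let $\mathbf v(x):=\partial_tg_t(x)|_{t=0}$, so that $|\mathbf v|=w(\rho)$. We now call $Q$ \emph{symmetric} if
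\[
 Q(g_tx)=\Rot_{kt}Q(x)\Rot_{kt}^{\mathsf T},\qquad Q(\mathsf Jx)=\mathsf JQ(x)\mathsf J .
\]
Such a map is determined by its restriction to $\{z=0\}$. On the $x_1$-axis it commutes with $\mathsf J$. The energy per unit of $t$ of a $g_t$-invariant set $X$ is
\[
 \mathscr E(Q,X):=p\int_{X\cap\{z=0\}}e_\eps(Q)\dd\HH^2 .
\]
If a surface $D$ with unit normal $\nu$ meets each orbit at most once, then the union of the orbits through $D$ has $\mathscr E=\int_De_\eps(Q)|\mathbf v\cdot\nu|\dd\HH^2$.

For $x_1\ne0$, consider the curve
\[
 \gamma_{x_1}(y):=\big(x_1\cos(py/x_1),\,-x_1\sin(py/x_1),\,x_1y\big).
\]
It starts at $(x_1,0,0)$, lies on the cylinder $\rho=|x_1|$, and is orthogonal to the orbits. If $|x_1|$ is bounded away from $0$ and $|y|$ is small, then $(x_1,y,t)\mapsto g_t(\gamma_{x_1}(y))$ is injective. In these coordinates, $\mathsf J$ acts by $(y,t)\mapsto(-y,-t)$. The metric on each cylinder is $w^2(\mathrm dy^2+\mathrm dt^2)$, with $w=w(x_1)$. The Euclidean metric is $\mathrm dx_1^2+w^2(\mathrm dy^2+\mathrm dt^2)$, up to a factor $1+O(|y|)$. In particular, the orbits through the arc $\{\gamma_{x_1}(y)\colon|y|\le Y\}$ contribute to $\mathscr E$, per unit of $x_1$, at least
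\begin{equation}\label{arc}
 \int_{-Y}^Y\Big(\frac12|\partial_yQ|^2+\frac{k^2}2|[\A,Q]|^2+\frac{w^2}{\eps^2}f(Q)\Big)\dd y .
\end{equation}

Modify the function $\alpha$ of Section~\ref{subsect:model} by multiplying it, in the upper half-plane, by a smooth cut-off that equals $1$ for $\eta\le\sqrt k$ and $0$ for $\eta\ge\sqrt k+1$. This changes~\eqref{model1} and~\eqref{model2} by $o(1)$. With $\ell:=w(R)/(k\eps)$, define
\[
 \bar Q:=\Rot_{kt}\,U_\ell\Big(\frac{k(x_1-R)}{w(R)},\,ky\Big)\,\Rot_{kt}^{\mathsf T}\qquad\text{for }R/2\le x_1\le L+1,\ |y|\le2/\sqrt k,
\]
and $\bar Q:=\psi(\e_3)$ in the rest of $\Omega_{L+1}$. This map is symmetric and Lipschitz. By~\eqref{model1} and~\eqref{model2},
\begin{equation}\label{helixup}
 \mathscr E(\bar Q,\Omega_L)\le\big(\kappa_*\Phi(R)+o(1)\big)|\log\eps|,\qquad \Phi(x_1):=w(x_1)+w'(R)(L-x_1).
\end{equation}
The function $\Phi$ is uniformly convex on $[-L,L]$, and has its minimum at $R$.

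Let $Q_\eps$ minimize $\mathscr E(\cdot,\Omega_L)$ among symmetric maps that equal $\bar Q$ on $\partial\Omega_L$. This is a Dirichlet problem on a disk, and its Euler-Lagrange system is~\eqref{EL} for symmetric maps. So $Q_\eps$ is an equilibrium. As in Section~\ref{sect:ring}, we have $|Q_\eps|\le C$ and $|\nabla Q_\eps|\le C/\eps$. By~\eqref{helixup}, condition~\eqref{H} holds on bounded subsets of $\Omega_L$. We extend $Q_\eps$ by $\bar Q$ to $\Omega_{L+1}$.

\subsection{The lower bound and the conclusion}

On the $x_1$-axis, $Q_\eps$ has type $-$ for $x_1\le-L$ and type $+$ for $x_1\ge L$. Around each bad point, a disk of radius $\eps/C$ in $\{z=0\}$ contributes at least $C^{-1}$ to $\mathscr E$. So the bad set is covered by $N\le C|\log\eps|$ intervals of radius $\eps$ centred on it.

Fix a small $\sigma>0$. We apply Lemma~\ref{lemma:grow} at scale $\eps$, with $\ell=\sigma/\eps$. It gives $t_*\ge(1-o(1))|\log\eps|$ and, after scaling back, intervals $I_t$ of radius at most $\sigma$. Let $R_\eps\in[-L,L]$ be the centre of $I_0$. We estimate two disjoint contributions to the energy.

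\emph{The line.} Let $D$ be the disk with diameter $I_{t_*}$ in the plane orthogonal to $\mathbf v(R_\eps,0,0)$. This plane contains the $x_1$-axis. For small $\sigma$, the disk meets each orbit at most once, and $|\mathbf v\cdot\nu|\ge w(R_\eps)-C\sigma$ on it. By~\eqref{circle}, the orbits through $D$ contribute at least
\[
 \big(\kappa_*w(R_\eps)-C\sigma-o(1)\big)|\log\eps| .
\]
They lie in $\{|\rho-|R_\eps||\le2\sigma\}$. The part outside $\Omega_L$, if any, contributes at most $C\sigma|\log\eps|$.

\emph{The wall.} Consider the points $x_1\in(R_\eps,L)$ of type $+$ such that $|x_1|>\sigma$ and $||x_1|-|R_\eps||>2\sigma$. By Lemma~\ref{lemma:grow}(iv), they fill $(R_\eps,L)$ up to a set of measure $C\sigma$. For each of them, we apply Lemma~\ref{lemma:wall} to both halves of~\eqref{arc}, with $Y=k^{-1/2}$ and $\omega=p/\eps$. It shows that~\eqref{arc} is at least
\begin{equation}\label{helixwall}
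 4s_*^2k\,(1-o(1))=\big(\kappa_*w'(R)-o(1)\big)|\log\eps| .
\end{equation}

Adding the two contributions, we get
\[
 \mathscr E(Q_\eps,\Omega_L)\ge\big(\kappa_*\Phi(R_\eps)-C\sigma-o(1)\big)|\log\eps| .
\]
By~\eqref{helixup} and the convexity of $\Phi$, it follows that $|R_\eps-R|\le C\sqrt\sigma+o(1)$.

Let $m$ be any limit of the measures $p\,|\log\eps|^{-1}e_\eps(Q_\eps)\,\HH^2$ on the closed disk $\overline\Omega_L\cap\{z=0\}$. The two lower bounds are local. Letting $\eps\to0$ and then $\sigma\to0$, they give
\[
 m\ge\kappa_*w(R)\,\delta_{(R,0,0)}+\kappa_*w'(R)\,\HH^1\mres\{(x_1,0,0)\colon R<x_1<L\}.
\]
The right-hand side has mass $\kappa_*\Phi(R)$, so equality holds by~\eqref{helixup}. The length element of $\Gamma$ is $w(R)\dd t$, the area element of $\mathscr W$ is $w(\rho)\dd\rho\dd t$, and $w'(R)=R/w(R)$. This proves~(iii).

Suppose that $x_n\to x\in\Omega_L$ and $d(Q_{\eps_n}(x_n))\ge\eta>0$. The same inequality holds along the orbit of $x_n$, so $x\in\mathscr S_\eta$. Then $\Theta(x)>0$ by Theorem~\ref{th:general}(ii), and $x\in\Gamma$ by~(iii). This proves~(i).

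Finally, fix a small $r>0$. By~(i), for small $\eps$ the type is constant on each of the intervals $[R-2r,R-r]$ and $[R+r,R+2r]$ of the $x_1$-axis. On the second one it is $+$, by Lemma~\ref{lemma:grow}(iv) with $\sigma$ small. On the first one it is $-$, since otherwise~\eqref{helixwall} would give mass to this interval in the limit. Consider the circle of radius $r$ about $(R,0,0)$ in the plane normal to $\Gamma$. The matrix $\mathsf J$ acts on it as the reflection across the $x_1$-axis. By Lemma~\ref{lemma:parity}, $Q_\eps$ is non-trivial on this circle. Up to orientation, the boundary of any disk as in~(ii) is homotopic to it in $\Omega_L\setminus\Gamma$. So~(ii) follows from~(i). \qed

\begin{thebibliography}{99}

\bibitem{AA} W.~K. Allard and F.~J. Almgren, The structure of stationary one dimensional varifolds with positive density, \emph{Invent. Math.} 34 (1976), 83--97.

\bibitem{ACS} F. Alouges, A. Chambolle and D. Stantejsky, The Saturn ring effect in nematic liquid crystals with external field: effective energy and hysteresis, \emph{Arch. Ration. Mech. Anal.} 241 (2021), 1403--1457.

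\bibitem{AS} L. Ambrosio and H.~M. Soner, A measure theoretic approach to higher codimension mean curvature flows, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} 25 (1997), 27--49.

\bibitem{BCDP} R. Badal, M. Cicalese, L. De Luca and M. Ponsiglione, $\Gamma$-convergence analysis of a generalized XY model: fractional vortices and string defects, \emph{Comm. Math. Phys.} 358 (2018), 705--739.

\bibitem{BP} A.~A. Belavin and A.~M. Polyakov, Metastable states of two-dimensional isotropic ferromagnets, \emph{JETP Lett.} 22 (1975), 245--247.

\bibitem{BBO} F. Bethuel, H. Brezis and G. Orlandi, Asymptotics for the Ginzburg-Landau equation in arbitrary dimensions, \emph{J. Funct. Anal.} 186 (2001), 432--520.

\bibitem{BOS} F. Bethuel, G. Orlandi and D. Smets, Convergence of the parabolic Ginzburg-Landau equation to motion by mean curvature, \emph{Ann. of Math.} 163 (2006), 37--163.

\bibitem{Can} G. Canevari, Line defects in the small elastic constant limit of a three-dimensional Landau-de Gennes model, \emph{Arch. Ration. Mech. Anal.} 223 (2017), 591--676; arXiv:1501.05236.

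\bibitem{CFW1} G. Canevari, H. Fu and W. Wang, Asymptotics of minimizers for Ginzburg-Landau-type functionals in high dimensions, arXiv:2605.04442.

\bibitem{CFW2} G. Canevari, H. Fu and W. Wang, Singular limits for three-dimensional global minimizers of Ginzburg-Landau-type functionals: uniform estimates and singular sets, arXiv:2606.27691.

\bibitem{CO} G. Canevari and G. Orlandi, Topological singular set of vector-valued maps, II: $\Gamma$-convergence for Ginzburg-Landau type functionals, \emph{Arch. Ration. Mech. Anal.} 241 (2021), 1065--1135.

\bibitem{DPMR} J. D\'avila, M. del Pino, M. Medina and R. Rodiac, Interacting helical vortex filaments in the three-dimensional Ginzburg-Landau equation, \emph{J. Eur. Math. Soc.} 24 (2022), 4143--4199.

\bibitem{DMP} F. Dipasquale, V. Millot and A. Pisante, Torus-like solutions for the Landau-de Gennes model. Part~II: Topology of $\mathbb S^1$-equivariant minimizers, \emph{J. Funct. Anal.} 286 (2024).

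\bibitem{FWW} H. Fu, H. Wang and W. Wang, Uniform estimates of Landau-de Gennes minimizers in the vanishing elasticity limit with line defects, arXiv:2508.01811.

\bibitem{GMM} M. Goldman, B. Merlet and V. Millot, A Ginzburg-Landau model with topologically induced free discontinuities, \emph{Ann. Inst. Fourier} 70 (2020), 2583--2675.

\bibitem{INSZ} R. Ignat, L. Nguyen, V. Slastikov and A. Zarnescu, Symmetry and multiplicity of solutions in a two-dimensional Landau-de Gennes model for liquid crystals, \emph{Arch. Ration. Mech. Anal.} 237 (2020), 1421--1473.

\bibitem{Jer} R.~L. Jerrard, Lower bounds for generalized Ginzburg-Landau functionals, \emph{SIAM J. Math. Anal.} 30 (1999), 721--746.

\bibitem{LR} F.-H. Lin and T. Rivi\`ere, A quantization property for static Ginzburg-Landau vortices, \emph{Comm. Pure Appl. Math.} 54 (2001), 206--228.

\bibitem{MV} V.~P. Mineyev and G.~E. Volovik, Planar and linear solitons in superfluid ${}^3$He, \emph{Phys. Rev. B} 18 (1978), 3197--3203.

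\bibitem{Mod} L. Modica, A gradient bound and a Liouville theorem for nonlinear Poisson equations, \emph{Comm. Pure Appl. Math.} 38 (1985), 679--684.

\bibitem{MN} H. Mori and H. Nakanishi, On the stability of topologically non-trivial point defects, \emph{J. Phys. Soc. Japan} 57 (1988), 1281--1286.

\bibitem{Pre} D. Preiss, Geometry of measures in $\R^n$: distribution, rectifiability, and densities, \emph{Ann. of Math.} 125 (1987), 537--643.

\bibitem{San} E. Sandier, Lower bounds for the energy of unit vector fields and applications, \emph{J. Funct. Anal.} 152 (1998), 379--403.

\bibitem{Yu} Y. Yu, Disclinations in limiting Landau-de Gennes theory, \emph{Arch. Ration. Mech. Anal.} 237 (2020), 147--200.

\end{thebibliography}

\end{document}
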